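\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Q}{{\mathbb Q}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\A}{{\mathcal A}}
\renewcommand{\S}{{\mathcal S}}
\newcommand{\Lie}{\operatorname{Lie}}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem*{remark}{Remark}
\newtheorem{question}{Question}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\begin{document}
\title{Entire Curves in Special Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We lift entire curves, with approximation and interpolation, along
fibrations whose fibres are generated by rational curves and abelian
varieties. Singular and multiple fibres are allowed. As a consequence,
every countable subset of a special projective threefold lies on an
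entire curve, with possible exceptions only in two classes coming from
Calabi--Yau threefolds and singular $K3$ surfaces.
\end{abstract}
\maketitle

\section{Introduction}
In \cite{W} Winkelmann showed that every countable subset of an
irreducible complex space lies on a holomorphic disk, and that
unirational projective varieties contain dense entire curves. He asked
whether a projective variety has a dense entire curve exactly when it
is special in the sense of Campana \cite{Ca}. This paper is about the
existence half of that question. Special manifolds are built from
towers of fibrations with singular and multiple fibres. Our aim is to
lift entire curves through such towers.

\section{Summary}
An {\em interpolation datum} on a complex manifold $X$ consists of a
closed disk $K\subset\C$, a closed discrete set $\Lambda\subset\C$, a
function $k:\Lambda\to\N$ and a holomorphic map $g$ from a
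neighbourhood of $K\cup\Lambda$ to $X$. We say that $X$ has the {\em
Runge property} if for every such datum there are entire curves
$\C\to X$ which are arbitrarily close to $g$ on $K$ and agree with $g$
to order $k(\lambda)$ at each $\lambda\in\Lambda$. In that case every
countable subset of $X$ lies on an entire curve, and so $X$ contains a
dense entire curve.

For threefolds we prove:
\begin{itemize}
\item
A special projective threefold $X$ has the Runge property, except
possibly in two cases. In the first, $\kappa(X)=0$ and all
quasi-\'etale covers of a minimal model have irregularity zero. In the
second, $\kappa(X)=2$ and the orbifold base of the Iitaka fibration is
a quotient of a singular $K3$ surface (theorem~\ref{three}).
\item
A projective threefold with $\kappa(X)=1$ has a dense entire curve if
and only if it is special (corollary~\ref{kappa1}).
\end{itemize}

In arbitrary dimension we prove:
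\begin{itemize}
\item
Let $X\to Y$ be a fibration whose general fibre is rationally
connected, an abelian variety or a $K3$ surface. If the orbifold base
is log Fano, or is an abelian variety with empty orbifold divisor,
then $X$ has the Runge property (theorem~\ref{fib}).
\item
Granting the existence of good minimal models, a special projective
manifold has the Runge property unless one of its orbifold bases is
fibred by quotients of products of irreducible Calabi--Yau and
symplectic varieties, none of them swept out by tori
(theorem~\ref{higher}).
\end{itemize}

All of this rests on one analytic result:
\begin{itemize}
\item
Along a fibration whose fibres are generated by moving rational curves
or abelian varieties, an entire curve which lifts locally lifts
globally, with approximation and interpolation
(theorem~\ref{lifting}). The orbifold conditions imposed by the upper
part of a tower can be kept throughout.
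\end{itemize}

These results fall short of a full answer to Winkelmann's question.
The exceptions listed above are not treated. Apart from
corollary~\ref{kappa1} we also say nothing about the converse
implication, which contains a form of the Green--Griffiths conjecture.

For surfaces the existence of dense entire curves follows from
\cite{BL} and, for general $K3$ surfaces, from \cite{O1}. For
rationally connected manifolds it is due to Campana and Winkelmann
\cite{CW2}, and these manifolds are now known to be Oka \cite{An}. The
Runge property is the case of the source $\C$ in the Oka-1 property of
\cite{AF}. Approximation of sections of rationally connected
fibrations is studied in \cite{DGX} and \cite{Wu}. To our knowledge
the statements above are new for $K3$ fibrations and for towers with
multiple fibres in dimension at least three.

\section{Preparations}
A {\em fibration} is a surjective morphism with connected fibres
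between projective manifolds, or a rational map which becomes such a
morphism on suitable birational models. ``Near $K$'' means ``on some
open neighbourhood of $K$''. We write $B_r$ for the polydisk of
radius $r$.

Let $\pi:X\to Y$ be a fibration and $D\subset Y$ a prime divisor. Let
$m(D)$ be the least multiplicity of a component of $\pi^*D$ which
dominates $D$. This number depends only on the valuation defined by
$D$. The {\em orbifold base} of $\pi$ is the pair $(Y,\Delta)$ with
\[
\Delta=\sum_D\Bigl(1-\frac1{m(D)}\Bigr)D.
\]
The manifold $X$ is {\em special} if every fibration
$X\dashrightarrow Y$ with $\dim Y>0$ has a model on which $K_Y+\Delta$
is not big \cite{Ca}. This remains true on all higher models, so we
may assume that $\Delta$ has simple normal crossings.

We need two standard analytic facts. Both use that the graph of a
holomorphic map from a convex domain has Stein neighbourhoods. Over
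compact convex sets a neighbourhood of the graph can therefore be
identified with a neighbourhood of the zero section of a trivial
bundle (see \cite{F}). We call this a choice of {\em fibre
coordinates}.

\begin{lemma}\label{near}
Let $\phi:X\to Z$ be a holomorphic map of complex manifolds, $U\subset
\C$ a domain and $g:U\to X$ holomorphic. Assume that $\phi$ is a
submersion at some point of $g(U)$. Let $k\in\N$.
\begin{enumerate}
\item
For $\lambda\in U$ there is an $l$ such that every germ which agrees
with $\phi\circ g$ to order $l$ at $\lambda$ has a lift which agrees
with $g$ to order $k$.
\item
Let $K\subset U$ be a closed disk, $\Lambda\subset K$ finite and
$\epsilon>0$. There are a larger closed disk $K'\subset U$, a finite
set $\Lambda'\subset K'$ and an $l$ with the following property. Every
holomorphic $\gamma$ which is close enough to $\phi\circ g$ on $K'$
and agrees with it to order $l$ on $\Lambda'$ has a lift near $K$
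which is $\epsilon$-close to $g$ and agrees with $g$ to order $k$ on
$\Lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
In fibre coordinates along $g$ and $\phi\circ g$ we have
$\phi(z,u)=M(z)u+O(|u|^2)$. Let $d\not\equiv0$ be a maximal minor of
$M$ and choose a holomorphic matrix $M'$ with $MM'=d\cdot I$. Then
\[
\phi(z,dM'v)=d^2\,(v+Q(z,v)),\qquad Q=O(|v|^2),
\]
with $Q$ holomorphic. If $\gamma=d^2c$ with $c$ small, the implicit
function theorem gives a holomorphic solution of $v+Q(z,v)=c$ with
$|v|\le2|c|$. In (1) take $l$ so large that $c$ vanishes to order
$k+1$ at $\lambda$. In (2) choose $K'$ with $d\ne0$ on its boundary,
and let $\Lambda'$ consist of $\Lambda$ and the zeros of $d$ in $K'$.
Then $c$ is small by the maximum principle.
\end{proof}

The second fact is the gluing of sprays (compare \cite{F}, Ch.~5). For
a bounded convex domain $\Omega\subset\C$ and $\alpha<\beta$ put
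\[
\Omega^-=\Omega\cap\{\Re z<\beta\},\quad
\Omega^+=\Omega\cap\{\Re z>\alpha\},\quad C=\Omega^-\cap\Omega^+ .
\]

\begin{lemma}\label{glue}
Let $p:Y\to Z$ be a holomorphic submersion, $P$ a polydisk or a point,
and $\Phi(z,w,u)$ a holomorphic map to $Y$ defined near
$\overline C\times\overline P\times\overline B_r$. Assume that
$p\circ\Phi=\gamma(z)$ and that each $\Phi(z,w,\cdot)$ is a submersion
to the fibre over $\gamma(z)$. Let $\epsilon>0$.

If $\Psi$ is holomorphic on $C\times P\times B_r$, satisfies
$p\circ\Psi=\gamma(z)$ and is close enough to $\Phi$, then there are
holomorphic maps $a^\pm:\Omega^\pm\times P\times B_{r/4}\to B_\epsilon$
with
\[
\Phi(z,w,u+a^-)=\Psi(z,w,u+a^+)\qquad(z\in C).
\]
The same holds with the signs interchanged. If $\Psi$ depends
holomorphically on further parameters, so do $a^\pm$.
\end{lemma}
\begin{proof}
The kernel of $\partial_u\Phi$ has a holomorphic complement. The
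implicit function theorem, applied in the direction of this
complement, gives $\Psi(z,w,u)=\Phi(z,w,u+c(z,w,u))$ for $|u|<3r/4$,
with $c$ small. A cut-off function in $\Re z$ and the Cauchy--Green
transform give bounded linear operators
$R^\pm:H^\infty(C)\to H^\infty(\Omega^\pm)$ with $R^-e-R^+e=e$. By
Cauchy's estimates $e\mapsto c(z,w,u+R^+e)$ is a contraction of a
small ball. Its fixed point depends holomorphically on all parameters.
Put $a^\pm=R^\pm e$.
\end{proof}

We also use two results on curves of low genus.

\begin{theorem}[Xu \cite{Xu}]\label{xu}
The smooth locus of a Fano variety with klt singularities is
rationally connected. In particular it contains very free rational
curves.
\end{theorem}

\begin{theorem}[Chen--Gounelas \cite{CG}]\label{cg}
Every projective $K3$ surface contains one-dimensional families of
curves of geometric genus one with arbitrarily large
self-intersection.
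\end{theorem}

\section{Families of groups}
\subsection{Admissible families}
Let $\pi:X\to Y$ be a fibration. A holomorphic map from a complex
manifold to $Y$ is {\em liftable} if each of its germs has a
holomorphic lift to $X$. We will express all orbifold conditions in
these terms.

\begin{definition}
A {\em family of groups} on $Y$ is a dominant, generically finite
rational map $h:\A\dashrightarrow Y$, where $\A\to S$ is either an
abelian scheme of positive relative dimension or the product
$S\times\C$, over a smooth variety $S$. Finite disjoint unions of such
families are allowed. A prime divisor of $\A$ is {\em horizontal} if
it dominates a component of $S$.

The family is {\em admissible} for $\pi$ if for every horizontal
divisor $\Gamma$ there are an \'etale map $U\to\A$ whose image meets
$\Gamma$ and a rational map $U\dashrightarrow X$ which lifts $h$.
\end{definition}

Such a lift is a point of the generic fibre of $\pi$ over the field
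$\C(U)$. By Nishimura's lemma admissibility therefore does not depend
on the smooth models of $X$ and $Y$. For $\pi=id_X$ every family is
admissible.

We shrink $S$ whenever convenient. An admissible $h$ is liftable on a
dense Zariski open set, and rational maps to $X$ are defined in
codimension one. Thus there is an algebraic set $\Sigma\subset\A$ of
codimension at least two such that $h$ is holomorphic and liftable on
$\A\setminus\Sigma$.

\begin{lemma}\label{criterion}
Let $Y\dashrightarrow Y'$ be a birational map to a normal variety
whose inverse contracts no divisor, and let $\Delta'$ be the
push-forward of $\Delta$. There is an algebraic set $\Sigma'\subset Y'$
of codimension at least two such that a family of groups
$h:\A\dashrightarrow Y'$ is admissible under the following condition.
For every horizontal divisor $\Gamma$, the generic point of $\Gamma$
is mapped outside $\Sigma'$, and for each component $D$ of $\Delta'$
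the multiplicity of $h^*D$ along $\Gamma$ is divisible by $m(D)$.
\end{lemma}
\begin{proof}
Choose $\Sigma'$ such that its complement is an open subset of $Y$ in
which the critical values of $\pi$ lie on disjoint smooth divisors
$D$. After enlarging $\Sigma'$, each point of such a $D$ has a
preimage at which $\pi$ is given in \'etale coordinates by
\[
y_1=x_1^{m(D)},\qquad y_i=x_i\quad(2\le i\le\dim Y).
\]
By assumption $y_1\circ h$ has an $m(D)$-th root on an \'etale
neighbourhood of the generic point of $\Gamma$. This gives the lift.
\end{proof}

\subsection{The quotient of a family}
Let $G\subset Y$ be a Zariski open set over which $h$ is finite and
\'etale. Each local inverse of $h$ transports the relative tangent
bundle of $\A\to S$ to a local subbundle of $TG$. We call these
subbundles the {\em branches} of $h$.

\begin{lemma}\label{quotient}
There is a fibration $p:Y\dashrightarrow Z$ with $\dim Z<\dim Y$ such
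that, on a Zariski open set, the sections of the branches and their
iterated brackets span $T_{Y/Z}$.
\end{lemma}
\begin{proof}
These vector fields span an algebraic foliation, which is regular
after shrinking $G$. The sets $h(\A_s\cap h^{-1}(G))$ are connected
and tangent to it. The end points of chains of $j$ such sets starting
at $y\in G$ form a constructible subset of the leaf through $y$. By
the Chow--Rashevskii theorem the union over all $j$ contains an open
piece of the leaf. Hence one of these constructible sets has the
dimension of the leaf, and the leaf is algebraic. A foliation with
algebraic leaves is tangent to the fibres of a rational map \cite{GM}.
Now take the Stein factorization.
\end{proof}

We call $p$ the {\em quotient} of $h$. The map $p\circ h$ factors
through $S$. Shrinking $S$, we assume that $S\to Z$ is a smooth
morphism.

\section{Lifting entire curves}
In this section $\pi:X\to Y$ and $p:Y\to Z$ are morphisms, $h$ is
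admissible for $\pi$, and $p$ is the quotient of $h$. We fix a Zariski
open set $G\subset Y$ whose complement $B$ is the support of an ample
divisor. Put $Z^\circ=p(G)$. For $G$ small enough the following holds.
\begin{itemize}
\item
The map $\pi$ is smooth over $G$, the maps $p$ and $p\circ\pi$ are
smooth over $Z^\circ$, and $G\to Z^\circ$ is a topological fibre
bundle with connected fibres \cite{V}.
\item
The map $h^{-1}(G)\to G$ is finite and \'etale, and $h^{-1}(G)$ does
not meet $\Sigma$.
\item
The branches and their brackets span $T_{Y/Z}$ at every point of $G$.
\item
The set $\Sigma$ has codimension at least two in every fibre of
$\A\to Z$ over $Z^\circ$.
\end{itemize}

\begin{theorem}\label{lifting}
Let $\gamma:\C\to Z$ be an entire curve which is liftable for
$p\circ\pi$. Let $(K,\Lambda,k,g)$ be an interpolation datum on $X$
with $p\circ\pi\circ g=\gamma$, such that no component of the domain
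of $g$ is mapped into $\pi^{-1}(B)$.

Then there is a liftable entire curve $f:\C\to Y$ with
$p\circ f=\gamma$ which is arbitrarily close to $\pi\circ g$ on $K$
and agrees with $\pi\circ g$ to order $k(\lambda)$ at each
$\lambda\in\Lambda$.
\end{theorem}

The proof takes the next three subsections. A map $F(z,\dots)$ to $Y$
with $p\circ F=\gamma(z)$ will be called a {\em section}.

\subsection{A spray which preserves liftability}
Embed $Y$ in a projective space and let $\hat Y$ be the affine cone
without its vertex. For large $d$ there are sections
$\xi_1,\dots,\xi_m$ of $T_{Y/Z}\otimes{\mathcal O}(d)$ which generate
this sheaf over $G$, vanish to high order along $B$, and come from
homogeneous vector fields on $\hat Y$.

The cokernel of $T_X\to\pi^*T_Y$ is supported over $B$, so it is
annihilated by a power of the ideal of $B$. Hence these vector fields
lift locally to $X\times_Y\hat Y$. Compose their flows and project to
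$Y$. By compactness and homogeneity there is a $c>0$ such that we
obtain a holomorphic map
\[
s(x,u)\in Y\qquad(x\in\hat Y,\ u\in\C^m,\ |u|\,|x|^d<c)
\]
with the following properties.
\begin{itemize}
\item
We have $s(x,0)=[x]$ and $p(s(x,u))=p([x])$.
\item
If $[x]\in G$, then $s(x,u)\in G$ and $\partial_us(x,0)$ maps onto
$T_{Y/Z}$.
\item
If $F=[\hat F]$ is liftable and $u$ is a holomorphic function with
$|u|\,|\hat F|^d<c$, then $s(\hat F,u)$ is liftable.
\end{itemize}

A holomorphic map $F$ to $Y$, defined on a convex domain minus an
analytic set of codimension at least two, extends meromorphically.
Hence $F=[\hat F]$ for a map $\hat F$ which is holomorphic on the
whole domain and nonzero wherever $F$ is holomorphic. In particular
$\hat F$ is bounded on compact sets, and the spray can be applied to
$F$ with a uniform bound for $u$.

\subsection{Approximation on a strip}
Fix a compact convex set $E\subset\C$ and a nonempty part
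$D=E\cap\{\Re z\le\tau\}$ with $\gamma(D)\subset Z^\circ$. Fix also a
closed polydisk $P$, a liftable section $f_1$ near $E$, a point
$\lambda\in E\setminus D$ and an integer $k$. The point $\lambda$ may
be absent, in which case the conditions involving it are dropped.

A section $F(z,w)$ is {\em almost liftable} if
\begin{itemize}
\item
it is holomorphic and liftable on a neighbourhood of $E\times P$ minus
an analytic set of codimension at least two, and
\item
this set misses $\{\lambda\}\times P$, and each $F(\cdot,w)$ agrees
with $f_1$ to order $k$ at $\lambda$.
\end{itemize}
Let $\S$ be the space of holomorphic sections defined near $D\times P$
with values in $G$, with the topology of uniform convergence on
$D\times P$. Let $\S_0\subset\S$ consist of those which extend to
almost liftable sections. Let $\S_1$ be the closure of $\S_0$ in $\S$.

\begin{proposition}\label{open}
The set $\S_1$ is open and closed in $\S$.
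\end{proposition}

The main step is the following lemma. It shows that one may move along
the groups $\A_s$ without leaving $\S_1$.

\begin{lemma}\label{subst}
Let $F\in\S_0$, let $\sigma$ be a lift of $F$ to $h^{-1}(G)$ near
$D\times P$, and let $v$ be a holomorphic section of
$\sigma^*\Lie(\A/S)$. If $\sigma+\exp v$ maps $D\times P$ into
$h^{-1}(G)$, then $h(\sigma+\exp v)\in\S_1$.
\end{lemma}
\begin{proof}
Choose a bounded convex domain $\Omega\supset E$, an open polydisk
$P'\supset P$ and numbers $\tau<\alpha<\beta<\Re\lambda$ such that $F$
is almost liftable near $\overline\Omega\times\overline{P'}$, and is
holomorphic with values in $G$ near
$\overline{\Omega^-}\times\overline{P'}$. The notation is that of
lemma~\ref{glue}. Put
\[
\Phi(z,w,u)=s\bigl(\hat F(z,w),(z-\lambda)^{k+1}u\bigr),\qquad|u|\le r .
\]
For small $r$ this is defined and liftable wherever $F$ is. Over
$\overline{\Omega^-}$ it has values in $G$ and is submersive in $u$.
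On the convex set
$\overline{\Omega^-}\times\overline{P'}\times\overline B_r$ we extend
$\sigma$ to a lift $\sigma(z,w,u)$ of $\Phi$, and we trivialize the
pull-back of $\Lie(\A/S)$.

The compact convex sets $D\times P$ and
$\overline C\times\overline{P'}$ are disjoint. By the Oka--Weil
theorem there is a polynomial map $v'$ which is as close as we like to
$v$ on the first set and to $0$ on the second. Put
\[
T(z,w,u,t)=\sigma(z,w,u)+\exp\bigl(v'(z,w)+t\bigr)\in\A\qquad(z\in\Omega^-).
\]
For small $t$ the map $T$ has values in $h^{-1}(G)$ over $C$, and
$h\circ T$ is close to $\Phi$ there. Lemma~\ref{glue} gives small
holomorphic maps $a^\pm(z,w,u,t)$ with
\[
h\circ T(z,w,u+a^-,t)=\Phi(z,w,u+a^+)\qquad(z\in C).
\]

Fix $(z,w)\in\Omega^-\times P'$. By Cauchy's estimates
$(u,t)\mapsto(u+a^-,t)$ is locally biholomorphic for $|u|<r/8$.
Moreover $T(z,w,\cdot,\cdot)$ is a submersion to the fibre of
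$\A\to Z$ over $\gamma(z)$: the variable $u$ gives all directions in
the fibre of $S\to Z$, and $t$ gives all directions in the group.
Therefore the set of $(z,w,u,t)$ with $T(z,w,u+a^-,t)\in\Sigma$ has
codimension at least two. For almost every $(u,t)$ its slice has
codimension at least two in $\Omega^-\times P'$. This slice does not
meet $C\times P'$.

Fix a very small $(u,t)$ of this kind. The left side of the last
formula on $\Omega^-\times P'$ and the right side on
$\Omega^+\times P'$ together define an almost liftable section. On
$D\times P$ it is as close to $h(\sigma+\exp v)$ as we like.
\end{proof}

\begin{remark}
The use of a polynomial which is large only on a thin collar is the
``scalar substitution'' of \cite{An}, which goes back to \cite{O1}. We
have added the base curve, liftability and the exceptional set of
codimension two. This last point is needed, since on an abelian fibre
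of dimension at least two the map $h$ may fail to be liftable at
isolated points. The use of brackets in the next proof is borrowed
from Anders\'en--Lempert theory \cite{AL}.
\end{remark}

\begin{proof}[Proof of the proposition]
Only openness has to be shown. Let $F\in\S_1$. Using fibre coordinates
we choose a neighbourhood $V$ of the graph of $F$ in
\[
\{(z,w,y):y\in G,\ p(y)=\gamma(z)\}
\]
which is the product of a convex domain and a ball. On $V$ the
branches of $h$ are globally defined subbundles of the vertical
tangent bundle.

Consider vertical holomorphic vector fields $\eta$ defined near the
part of $V$ over $D\times P$. Call $\eta$ {\em good} if its flow, in
positive and negative real time, takes elements of $\S_1$ to elements
of $\S_1$ as long as their graphs stay in $V$.

A section $\eta$ of a branch is good. Indeed, its flow lines lift to
fibres of $\A\to S$. Hence the flow takes $F'\in\S_0$ to a map
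$h(\sigma+\exp v)$, where $v$ is the integral of the lifted velocity.
This map lies in $\S_1$ by lemma~\ref{subst}, and we pass from $\S_0$
to $\S_1$ by continuity of the flow.

The flows of $\eta+\eta'$ and of $[\eta,\eta']$ are locally uniform
limits of compositions of flows of $\eta$ and $\eta'$. Since $\S_1$ is
closed, sums and brackets of good fields are good.

As $V$ is Stein, there are finitely many iterated brackets
$\eta_1,\dots,\eta_l$ of sections of branches which span the vertical
tangent bundle along the graph of $F$ over $D\times P$. A function
$\varphi(z,w)$ is constant along vertical fields, so
$\varphi[\eta,\eta']=[\varphi\eta,\eta']$. Thus $\sum\varphi_j\eta_j$
is good for all functions $\varphi_j$ holomorphic near $D\times P$.
Choose a holomorphic right inverse of $(\eta_1,\dots,\eta_l)$ along
the graph. By the implicit function theorem every element of $\S$
close to $F$ is the image of $F$ under the time one flow of such a
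field, with small $\varphi_j$. Hence it lies in $\S_1$.
\end{proof}

\subsection{Extension of sections}
\begin{lemma}\label{bump}
Let $A'\subset\C$ be compact and convex, and let
$A=A'\cap\{\Re z\le0\}$ be nonempty. Let $f$ and $f_1$ be liftable
sections near $A$ and near $A'\cap\{\Re z\ge0\}$ respectively, neither
of them contained in $B$. Let $\Lambda_0\subset A$ be finite,
$\lambda\in A'\setminus A$ and $k\in\N$.

Then there is a liftable section near $A'$ which is arbitrarily close
to $f$ on $A$, agrees with $f$ to order $k$ on $\Lambda_0$, and agrees
with $f_1$ to order $k$ at $\lambda$.
\end{lemma}
\begin{proof}
Choose a bounded convex domain $\Omega\supset A'$ and a number
$0<\alpha<\Re\lambda$ such that $f$ is defined near
$\overline\Omega\cap\{\Re z\le\alpha\}$ and $f_1$ near
$E=\overline\Omega\cap\{\Re z\ge\alpha\}$. For generic $\alpha$ both
maps take the segment $I=\overline\Omega\cap\{\Re z=\alpha\}$ into
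$G$.

Since $G\to Z^\circ$ is a bundle with connected fibres, $f_1|_I$ and
$f|_I$ are homotopic through continuous sections with values in $G$.
We make this homotopy holomorphic in $z$. Embed the affine variety $G$
in some $\C^N$ and approximate the homotopy by a polynomial map in $z$
and the time. Add a correction, linear in time, so that the ends are
exactly $f_1$ and $f$. Then apply a holomorphic retraction onto
$\{(z,y):y\in G,\ p(y)=\gamma(z)\}$ which preserves $z$ (\cite{F},
Ch.~3). We obtain a homotopy of holomorphic sections with values in
$G$ on a fixed neighbourhood of $I$. Choose
$\alpha<\tau<\Re\lambda$ such that $D=E\cap\{\Re z\le\tau\}$ lies in
this neighbourhood and $f$ is defined near
$\overline\Omega\cap\{\Re z\le\tau\}$.

Let $b(z)=\prod_{\mu\in\Lambda_0}(z-\mu)^{k+1}$ and put
$\Phi(z,u)=s(\hat f(z),b(z)u)$ for $u\in P=\overline B_r$. For small
$r$ this is a liftable section, which over $D$ has values in $G$ and
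is submersive in $u$. The map $(z,u)\mapsto f_1(z)$ lies in $\S_0$.
Our homotopy, followed by $\Phi(z,tu)$ for $0\le t\le1$, joins it to
$\Phi$ inside $\S$. By prop.~\ref{open} we get $\Phi\in\S_1$.

Thus $\Phi$ can be approximated on $D\times P$ by an almost liftable
section $\Psi$. Lemma~\ref{glue}, with $\beta=\tau$, gives
\[
\Phi(z,u+a^-(z,u))=\Psi(z,u+a^+(z,u))\qquad(z\in C).
\]
The map $(z,u)\mapsto(z,u+a^+)$ is locally biholomorphic for
$|u|<r/8$. So the preimage of the exceptional set of $\Psi$ has
codimension at least two, and its projection to the $u$-space has
measure zero. For a small $u$ outside this projection the two sides
define the required section on $\Omega$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{lifting}]
By assumption $\gamma(\C)$ meets $Z^\circ$. Every $z\in\C$ has a
neighbourhood $U_z$ with a lift $g_z:U_z\to X$ of $\gamma$. We may
assume that $g_z$ is not contained in $\pi^{-1}(B)$. Indeed, near
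$g_z(z)$ there are holomorphic vector fields tangent to the fibres of
$p\circ\pi$ which span these fibres over $Z^\circ$. Each such fibre is
irreducible and meets $\pi^{-1}(G)$, so a generic small flow will do.
For $z\in\Lambda$ we take $g_z=g$. We also arrange
$U_z\cap\Lambda\subset\{z\}$ for all $z$.

Let $K_\rho$ be the closed disk of radius $\rho$ concentric with $K$.
Suppose that $f$ is a liftable section near $K_\rho$, not contained in
$B$, with the prescribed jets on $\Lambda\cap K_\rho$. Let $R>\rho$.
There is a $\delta>0$ such that for $\rho\le\rho'\le R$ every cap cut
off from $K_{\rho'+\delta}$ by a tangent line of $K_{\rho'}$ lies in
some $U_z$.

Cutting off finitely many such caps from $K_{\rho+\delta}$ leaves a
convex set which lies in the domain of $f$ and contains no new point
of $\Lambda$. We put the caps back one at a time by lemma~\ref{bump},
using $f_1=\pi\circ g_z$. After finitely many rounds we have a
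liftable section near $K_R$ with the prescribed jets on
$\Lambda\cap K_R$. It approximates $f$ on $K_\rho$ and agrees with $f$
to any given order on any given finite subset of $K_\rho$.

Starting with $\pi\circ g$, we obtain in this way liftable sections
$f_j$ near disks $K_{\rho_j}$ with $\rho_j\to\infty$, converging
locally uniformly to a section $f$ on $\C$. It remains to arrange that
$f$ is liftable. Choose $\rho_j$ such that $f_j$ does not meet $B$ on
the boundary of $K_{\rho_j}$. At all later stages we preserve the jets
of $f_j$, to high order, on the finite set
$f_j^{-1}(B)\cap K_{\rho_j}$. If the later approximations are close
enough, then by Hurwitz's theorem $f$ meets $B$ at no other point of
$K_{\rho_j}$. Outside $f^{-1}(B)$ the curve $f$ is liftable because
$\pi$ is smooth over $G$. At the points of $f^{-1}(B)$ it is liftable
by lemma~\ref{near}(1).
\end{proof}

\subsection{Towers}
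A {\em tower} on $X$ is a sequence of fibrations
\[
X=Y_0\dashrightarrow Y_1\dashrightarrow\dots\dashrightarrow Y_r
\]
in which each $Y_i\dashrightarrow Y_{i+1}$ is the quotient of a family
of groups admissible for $X\dashrightarrow Y_i$. We can choose smooth
models on which all these maps are morphisms, beginning with $Y_r$.

\begin{corollary}\label{tower}
If $X$ has a tower which ends in a point, then $X$ has the Runge
property.
\end{corollary}
\begin{proof}
Consider an interpolation datum. By a small perturbation in fibre
coordinates which preserves the prescribed jets, we may assume that no
component of the domain of $g$ is mapped into a given proper algebraic
subset of $X$. In particular $g$ lifts to any given higher model. So
we may assume that the tower consists of morphisms, and that no
component of the domain of $g$ is mapped into the preimage of one of
the divisors $B$ belonging to its steps.

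Let $\pi_i:X\to Y_i$ be the projection. We show by descending
induction on $i$ that, for every such datum, $\pi_i\circ g$ can be
approximated and interpolated by liftable entire curves in $Y_i$. This
is trivial for $i=r$.

Assume it for $i+1$. Enlarge the disk and the discrete set and raise
the orders, as required by lemma~\ref{near} for $\phi=\pi_{i+1}$. Here
we use part (2) for $K$ and part (1) for the points of
$\Lambda\setminus K$. We obtain a liftable entire curve $\gamma$ in
$Y_{i+1}$ and a lift $g'$ of $\gamma$ near $K\cup\Lambda$ which is
close to $g$ on $K$ and has the prescribed jets. If the approximation
is close and the orders are high, no component of $g'$ lies over $B$.
Theorem~\ref{lifting}, applied to $\gamma$ and $g'$, gives the claim
for $i$. The case $i=0$ is the assertion.
\end{proof}

\begin{corollary}
For any tower of morphisms, $X$ has a dense entire curve if and only
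if $Y_r$ has a dense liftable entire curve.
\end{corollary}
\begin{proof}
One direction is clear. For the other it suffices to treat one step,
in the notation of theorem~\ref{lifting}. Replace the dense curve
$\gamma$ by $\gamma\circ\sin$, so that it takes each of its values
outside every disk. Let $(W_j)$ be a countable basis of the topology
of $G$. Choose distinct points $\lambda_j\to\infty$ with
$\gamma(\lambda_j)\in p(W_j)$, and local lifts of $\gamma$ at
$\lambda_j$ through points of $\pi^{-1}(W_j)$. By the theorem there is
a liftable $f$ with $f(\lambda_j)\in W_j$ for all $j$.
\end{proof}

\section{Special manifolds}
\subsection{Existence of admissible families}
The geometric generic fibre of a fibration is a variety over a field
isomorphic to $\C$. A family of groups on it is defined over a finite
extension of the function field of the base. It therefore spreads out
to a family of groups on the total space, with the same horizontal
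divisors. We use this without further comment.

\begin{lemma}\label{fano}
Let $(Y,\Delta)$ be the orbifold base of $\pi$, and assume that this
pair is klt. If $K_Y+\Delta$ is not pseudoeffective, there is an
admissible family. If $-(K_Y+\Delta)$ is ample, there is one whose
quotient is a point.
\end{lemma}
\begin{proof}
By \cite{BCHM} there is a birational contraction to a Mori fibre space
$(Y',\Delta')\to T$. In the ample case we take instead $Y'=Y$ and let
$T$ be a point. The geometric generic fibre $(F,\Delta_F)$ is klt, and
$L=-(K_F+\Delta_F)$ is ample. Consider the ring
$R=\bigoplus_{j\ge0}H^0(F,\lfloor jL\rfloor)$ and the projective cone
$V=\operatorname{Proj}R[x]$, where $\deg x=1$.

We recall its standard properties (see \cite{Ko2}). The affine cone is
klt. The divisor $H=\{x=0\}$ is isomorphic to $F$ with different
$\Delta_F$, so $V$ is klt near $H$ by inversion of adjunction. Moreover
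$-K_V\sim_\Q2H$ is ample. Away from the vertex $V$ projects to $F$
with affine curves as fibres, and the pull-back of a component $D$ of
$\Delta_F$ is $m(D)$ times a prime divisor.

By theorem~\ref{xu} the smooth locus of $V$ contains very free
rational curves. A general one avoids the vertex and the preimage of
the set $\Sigma'$ of lemma~\ref{criterion} (\cite{Ko1}, II.3.7). Its
projection to $F$ is non-constant, and meets each $D$ with
multiplicities divisible by $m(D)$. The tangent directions of these
curves span the tangent space at a general point of $F$. Hence
finitely many subfamilies of dimension $\dim F-1$ form a family of
groups whose branches span $TF$. It is admissible by
lemma~\ref{criterion}.
\end{proof}

\begin{remark}
Orbifold curves on Fano orbifolds are constructed in \cite{LT} and
\cite{CT}. The reduction to the smooth locus of an auxiliary Fano
variety is also used in \cite{LT}.
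\end{remark}

Now let $(F,\Delta_F)$ be a klt pair with coefficients $1-1/m(D)$ and
$K_F+\Delta_F\sim_\Q0$. An {\em orbifold cover} is a finite normal
cover with ramification index $m(D)$ over every prime divisor $D$. One
such cover is the index one cover, which has canonical singularities
and trivial canonical class (\cite{Ko3}, Ch.~2).

\begin{definition}
A normal projective variety is {\em swept out by tori} if it is the
image of an abelian scheme of positive relative dimension under a
generically finite rational map which contracts no horizontal divisor.
\end{definition}

If the variety is smooth with trivial canonical bundle, the condition
on divisors is automatic. Indeed, the pull-back of the volume form
restricts to a section of a trivial bundle on a general fibre
$\A_s$. It thus vanishes on no horizontal divisor, whereas it vanishes
on every contracted divisor. In particular abelian varieties and, by
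theorem~\ref{cg}, smooth $K3$ surfaces are swept out by tori.

\begin{lemma}\label{cy}
Assume that the orbifold base $(Y,\Delta)$ of $\pi$ is klt and has a
good minimal model $(Y',\Delta')$. Let $(F,\Delta_F)$ be the geometric
generic fibre of its Iitaka fibration. If some orbifold cover of
$(F,\Delta_F)$ is swept out by tori, there is an admissible family.
\end{lemma}
\begin{proof}
Compose the family with the cover. Each horizontal divisor is mapped
onto a divisor $D$ of $F$, with ramification index divisible by
$m(D)$. Apply lemma~\ref{criterion}.
\end{proof}

\subsection{Fibrations}
Call a projective manifold {\em spanned} if it has a family of groups
whose quotient is a point. Rationally connected manifolds and abelian
varieties are spanned.

So is every $K3$ surface. Take a family of genus one curves with
positive self-intersection (theorem~\ref{cg}). If its quotient were a
curve, the members would be the fibres of a pencil with a base point.
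A horizontal divisor would then be contracted, which we have just seen
to be impossible.

Products of spanned manifolds are spanned, and so are their images
under generically finite rational maps. This covers all surfaces of
Kodaira dimension zero and the Hilbert schemes of points on $K3$
surfaces.

\begin{definition}\label{exc}
A fibration onto a surface is {\em exceptional} if, on some model with
normal crossings, its orbifold base has a minimal model $(F,\Delta_F)$
with $K_F+\Delta_F\sim_\Q0$ such that the index one cover is a
singular $K3$ surface and no orbifold cover is swept out by tori.
\end{definition}

Thus a fibration is not exceptional if this $K3$ surface has an
elliptic fibration or a smooth quasi-\'etale cover.

\begin{theorem}\label{fib}
Let $\pi:X\to Y$ be a fibration whose geometric generic fibre is
spanned, with orbifold base $(Y,\Delta)$. Then $X$ has the Runge
property in each of the following cases.
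\begin{enumerate}
\item The pair $(Y,\Delta)$ is klt and $-(K_Y+\Delta)$ is ample.
\item The base $Y$ is an abelian variety and $\Delta=0$.
\item The base $Y$ is a curve and $\deg(K_Y+\Delta)\le0$.
\item The manifold $X$ is special, $\dim Y=2$, and $\pi$ is not
exceptional.
\end{enumerate}
\end{theorem}
\begin{proof}
The map $\pi$ is the quotient of a family of groups on $X$, so it is
the first step of a tower. By cor.~\ref{tower} it suffices to continue
this tower down to a point.

In case (1) use lemma~\ref{fano}. In case (2) the identity of $Y$ is
an admissible family by lemma~\ref{criterion}. In case (3) use
lemma~\ref{fano} if the degree is negative. If it is zero, the index
one cover is an elliptic curve and lemma~\ref{cy} applies.

In case (4) pass to a model on which $\Delta$ has simple normal
crossings and $K_Y+\Delta$ is not big. If this divisor is not
pseudoeffective, use lemma~\ref{fano}. Otherwise the pair has a good
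minimal model, and the fibre $F$ of lemma~\ref{cy} has dimension one
or two. Its index one cover is an elliptic curve, an abelian surface
or a $K3$ surface with at most du Val singularities. As $\pi$ is not
exceptional, lemma~\ref{cy} gives an admissible family. Its quotient
is a point or a curve. If it is a curve, its orbifold base has degree
at most zero because $X$ is special, and we finish as in case (3).
\end{proof}

\subsection{Threefolds}
\begin{theorem}\label{three}
Let $X$ be a special projective threefold. Then $X$ has the Runge
property, except possibly in the following two cases.
\begin{enumerate}
\item
$\kappa(X)=0$, and every quasi-\'etale cover of a minimal model of $X$
has irregularity zero.
\item
$\kappa(X)=2$, and the Iitaka fibration is exceptional in the sense of
def.~\ref{exc}.
\end{enumerate}
\end{theorem}
\begin{proof}
We use the minimal model program and abundance in dimension three. As
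in the proof of cor.~\ref{tower}, we may replace $X$ by a higher
model. Since $X$ is special, $\kappa(X)<3$.

If $\kappa(X)=-\infty$, then $X$ is uniruled. Its maximal rationally
connected fibration has spanned fibres and a base of dimension at most
two. If the base is a surface, then $\Delta=0$ on every model by
Tsen's theorem. The minimal model of the base and its index one cover
are then smooth, so the fibration is not exceptional.
Theorem~\ref{fib} applies.

Let $\kappa(X)=0$, and suppose that some quasi-\'etale cover of a
minimal model is irregular. By the decomposition theorem \cite{HP} a
further cover is an abelian threefold, or the product of an elliptic
curve and a $K3$ surface. Hence $X$ is spanned, and cor.~\ref{tower}
applies.

If $\kappa(X)=1$ or $2$, the fibres of the Iitaka fibration are
surfaces of Kodaira dimension zero or elliptic curves. They are
spanned, and we apply case (3) or (4) of theorem~\ref{fib}.
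\end{proof}

\begin{corollary}\label{kappa1}
For a projective threefold $X$ with $\kappa(X)=1$ the following are
equivalent.
\begin{enumerate}
\item $X$ is special.
\item $X$ has the Runge property.
\item $X$ has a dense entire curve.
\end{enumerate}
\end{corollary}
\begin{proof}
It remains to show that (3) implies (1). The dense curve lifts to a
model on which the Iitaka fibration $X\to Y$ is a morphism. Its
projection to the curve $Y$ is non-constant, and has multiplicity at
least $m(D)$ wherever it meets a point $D$. By Nevanlinna theory this
forces $\deg(K_Y+\Delta)\le0$ (see \cite{CW1}).

The general fibres have Kodaira dimension zero, so they are special.
Every fibration of general type on $X$ contracts them \cite{Ca}. Such
a fibration would thus coincide with $X\to Y$, which is not of general
type.
\end{proof}

\subsection{Higher dimension}
Good minimal models for klt pairs with pseudoeffective log canonical
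class are known to exist in dimension at most three. Their existence
in general has been announced in \cite{O2} and \cite{O3}. We state it
as a hypothesis.

\begin{theorem}\label{higher}
Let $X$ be a special projective manifold. Assume that good minimal
models exist for such pairs in dimension at most $\dim X$. Then at
least one of the following holds.
\begin{enumerate}
\item
$X$ has the Runge property.
\item
There is a fibration $X\dashrightarrow Y$ whose orbifold base has a
good minimal model with the following property. The geometric generic
fibre of its Iitaka fibration has an orbifold cover
$V_1\times\dots\times V_l$ with $l\ge1$, where each $V_i$ is an
irreducible Calabi--Yau or irreducible symplectic variety which is not
swept out by tori.
\end{enumerate}
\end{theorem}
\begin{proof}
Take a tower on $X$ which cannot be continued, and let $Y$ be its last
term. If $Y$ is a point, (1) holds by cor.~\ref{tower}.

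Otherwise choose a model on which $\Delta$ has simple normal crossings
and $K_Y+\Delta$ is not big. There is no admissible family, so
$K_Y+\Delta$ is pseudoeffective by lemma~\ref{fano}. The pair
therefore has a good minimal model, and the fibre $(F,\Delta_F)$ has
positive dimension. By \cite{HP} its index one cover has a
quasi-\'etale cover $A\times V_1\times\dots\times V_l$, with $A$ an
abelian variety and each $V_i$ irreducible Calabi--Yau or symplectic.
If $\dim A>0$, or if some $V_i$ is swept out by tori, then the product
is swept out by tori. This is excluded by lemma~\ref{cy}, so (2)
holds.
\end{proof}

\begin{question}
Does every projective $K3$ surface with du Val singularities have a
quasi-\'etale cover which is swept out by tori?
\end{question}

A positive answer would remove the second exception in
theorem~\ref{three}. The first one seems to need a different method,
since a general quintic threefold is not expected to be covered by
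elliptic curves.

\begin{thebibliography}{BCHM}
\bibitem[AF]{AF} A.~Alarc\'on, F.~Forstneri\v c: Oka-1 manifolds.
Math.~Z. (2025).
\bibitem[An]{An} S.~An, Y.-H.~Du, B.~Guo, P.-C.~Wang, S.-Y.~Xie: A
local approximation characterization of Oka manifolds.
arXiv:2610.10475.
\bibitem[AL]{AL} E.~Anders\'en, L.~Lempert: On the group of
holomorphic automorphisms of $\C^n$. Invent.~Math. 110 (1992).
\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan:
Existence of minimal models for varieties of log general type.
J.~Amer.~Math.~Soc. 23 (2010).
\bibitem[BL]{BL} G.~Buzzard, S.~Lu: Algebraic surfaces holomorphically
dominable by $\C^2$. Invent.~Math. 139 (2000).
\bibitem[Ca]{Ca} F.~Campana: Orbifolds, special varieties and
classification theory. Ann.~Inst.~Fourier 54 (2004).
\bibitem[CW1]{CW1} F.~Campana, J.~Winkelmann: A Brody theorem for
orbifolds. Manuscripta Math. 128 (2009).
\bibitem[CW2]{CW2} F.~Campana, J.~Winkelmann: Dense entire curves in
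rationally connected manifolds (with an appendix by J.~Koll\'ar).
Algebr.~Geom. 10 (2023).
\bibitem[CT]{CT} J.-C.~Chen, H.-H.~Tseng: Klt weak log Fano orbifolds
are Campana rationally connected. arXiv:2611.15191.
\bibitem[CG]{CG} X.~Chen, F.~Gounelas: Curves of maximal moduli on
$K3$ surfaces. Forum Math.~Sigma 10 (2022).
\bibitem[DGX]{DGX} Y.-H.~Du, B.~Guo, S.-Y.~Xie: Algebraic
approximation and Oka maps for rationally connected fibrations.
arXiv:2609.11883.
\bibitem[F]{F} F.~Forstneri\v c: Stein Manifolds and Holomorphic
Mappings. 2nd ed., Springer, 2017.
\bibitem[GM]{GM} X.~G\'omez-Mont: Integrals for holomorphic foliations
with singularities having all leaves compact. Ann.~Inst.~Fourier 39
(1989).
\bibitem[HP]{HP} A.~H\"oring, T.~Peternell: Algebraic integrability of
foliations with numerically trivial canonical bundle. Invent.~Math.
216 (2019).
\bibitem[Ko1]{Ko1} J.~Koll\'ar: Rational Curves on Algebraic
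Varieties. Springer, 1996.
\bibitem[Ko2]{Ko2} J.~Koll\'ar: Seifert $G_m$-bundles.
arXiv:math/0404386.
\bibitem[Ko3]{Ko3} J.~Koll\'ar: Singularities of the Minimal Model
Program. Cambridge University Press, 2013.
\bibitem[LT]{LT} B.~Lehmann, S.~Tanimoto: Fano orbifolds admit free
Campana curves. arXiv:2609.37513.
\bibitem[O1]{O1} OpenAI: Every complex $K3$ surface is Oka. Preprint,
2026, github.com/openai/math.
\bibitem[O2]{O2} OpenAI: Minimal models and Mori fibre spaces for
generalized log canonical $\Q$-pairs. Preprint, 2026,
github.com/openai/math.
\bibitem[O3]{O3} OpenAI: Log abundance in characteristic zero.
Preprint, 2026, github.com/openai/math.
\bibitem[V]{V} J.-L.~Verdier: Stratifications de Whitney et
th\'eor\`eme de Bertini--Sard. Invent.~Math. 36 (1976).
\bibitem[W]{W} J.~Winkelmann: Non-degenerate maps and sets. Math.~Z.
249 (2005); arXiv:math/0305170.
\bibitem[Wu]{Wu} P.~Wu: Approximation of sections over real curves.
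arXiv:2611.41331.
\bibitem[Xu]{Xu} Z.~Xu: Free rational curves on singular Fano
varieties. arXiv:2611.30137.
\end{thebibliography}
\end{document}
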